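\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathit{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathit{id}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}

\title[Splitting theorems for rank two bundles]{Splitting theorems for rank two bundles on complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discriminant of any holomorphic vector bundle of rank two on a simple complex torus of dimension at least five is a rational multiple of the square of a N\'eron--Severi class. This gives a cohomological form of Hartshorne's conjecture in codimension two on simple abelian varieties of dimension at least six: Every smooth subvariety has the cycle class and the Chern classes of a complete intersection of two divisor classes, which may be conjugate over a quadratic field. On simple non-algebraic tori of dimension at least five we deduce that every rank two bundle is built from line bundles. The proof rests on a trace identity for the action of translations on the bundle.
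\end{abstract}

\maketitle

\section{Introduction}

Let $X=V/\Lambda$ be a complex torus of dimension $g$, and write $\NS(X)_\bbQ$ for the space of rational cohomology classes of type $(1,1)$. The torus is called simple if it has no subtori other than zero and itself. To a holomorphic vector bundle $E$ of rank two on $X$ one attaches the discriminant
\[ \delta(E) \;=\; c_1(E)^2-4c_2(E) \;\in\; H^4(X,\bbQ), \]
which does not change when $E$ is tensored with a line bundle. If $E$ is an extension of two line bundles, then $\delta(E)$ is the square of the difference of their first Chern classes.

\medskip

Hartshorne has conjectured that on a projective space of large dimension every rank two bundle splits, so that every smooth subvariety of codimension two is a complete intersection~\cite{Ha2}. The cohomological form of this problem asks whether the Chern polynomial of a rank two bundle has its roots among the divisor classes, after extending the coefficients. On projective space this holds for trivial reasons. On a torus it is a strong condition, for $H^4(X,\bbQ)$ may contain algebraic classes that are not polynomials in divisor classes, and a polynomial in divisor classes need not be a square. Topology gives no reason to expect it: Every class in $H^4(X,\bbZ)$ has a positive multiple which is the discriminant of a topological bundle~\cite[prop.~2.1]{BV}. Nevertheless, without any stability hypothesis or bound on the Chern classes, we show

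\medskip \begin{thm} \label{thm:main}
Let $X$ be a simple complex torus of dimension $g\geq 5$. Then for every holomorphic vector bundle $E$ of rank two on $X$ one has
\[ \delta(E) \;=\; \lambda\cdot \eta^2 \quad \textnormal{\em with} \quad \lambda\in \bbQ, \;\; \eta\in \NS(X)_\bbQ. \]
\end{thm} \medskip

For an arbitrary torus we will see in section~\ref{sec:proof} that all exceptions are caused by quotients of dimension at most four. In section~\ref{sec:families} we prove a corresponding statement for the Abel--Jacobi invariants of a family of bundles.

\medskip

The classical restrictions on the Chern classes of a rank two bundle are congruences, which come from the Riemann--Roch theorem, and inequalities such as the one of Bogomolov~\cite{Bo}. On abelian varieties, congruences were used by Benoist and Debarre~\cite{BD} to restrict the classes of smooth subvarieties. Theorem~\ref{thm:main} instead comes from quadratic equations. Its proof in sections~\ref{sec:trace} and~\ref{sec:proof} has two ingredients. The first is that the infinitesimal translations of $E$ anticommute in the algebra $H^\bullet(X,\End\,E)$. This is the flat case of Kapranov's observation that the Atiyah class~\cite{At} makes every bundle a module over the shifted tangent bundle~\cite{Ka}. The second is the vanishing of $\Lambda^3E$, in the form of the polarized Cayley--Hamilton identity~\cite{Pr}. Together they show that $\delta(E)$, viewed as a linear map between two exterior squares, sends decomposable bivectors to decomposable bivectors. Such maps are classified in the appendix, and the rationality of $\delta(E)$ rules out the degenerate ones.

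\medskip

By the Barth--Lefschetz theorem of Sommese~\cite{So} and the Serre construction, which were combined for a similar purpose in~\cite{BD}, theorem~\ref{thm:main} applies to subvarieties. In section~\ref{sec:subvarieties} we obtain

\medskip \begin{thm} \label{thm:sub}
Let $Y$ be a smooth connected subvariety of codimension two in a simple complex abelian variety $X$ of dimension $g\geq 6$. Then there are a number field $K$ of degree at most two and classes $\eta_1,\eta_2\in \NS(X)_\bbQ\otimes K$ such that
\[ [Y] \;=\; \eta_1\eta_2 \quad \textnormal{\em and} \quad c(N_{Y/X}) \;=\; (1+\eta_1)(1+\eta_2)|_Y. \]
\end{thm} \medskip

If the torus is not algebraic, one can pass from the Chern classes to the bundle itself. Voisin~\cite{Vo} and Verbitsky~\cite{Ve} used the Uhlenbeck--Yau theorem to describe sheaves on general tori whose Hodge classes of degree four are known in advance. With theorem~\ref{thm:main} their argument needs no such knowledge in rank two, and in section~\ref{sec:splitting} we get

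\medskip \begin{thm} \label{thm:nonalg}
Let $X$ be a simple non-algebraic complex torus of dimension $g\geq 5$. Then every holomorphic vector bundle of rank two on $X$ is an extension of two line bundles or the direct image of a line bundle under an isogeny of degree two.
\end{thm} \medskip

\noindent
This is the analogue of Hartshorne's conjecture for these tori; it fails in dimension two~\cite{EF}. We do not prove the same statement for abelian varieties, where it would exclude stable rank two bundles on $\bbP^g$. What we can say there is contained in theorem~\ref{thm:semistable}.

\section{Subvarieties of codimension two} \label{sec:subvarieties}

In this section and the next one we take theorem~\ref{thm:main} for granted. Throughout the paper we identify de Rham and Dolbeault classes on $X$ with translation invariant forms. Real classes of type $(1,1)$ then correspond to Hermitian forms on $V$, and K\"ahler classes to positive definite ones. We will use three standard facts.

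\begin{itemize}
\item[(H1)] If $X$ is simple, every non-zero class in $\NS(X)_\bbQ$ is non-degenerate, because its radical is the tangent space of a subtorus. \smallskip
\item[(H2)] If $L$ is a line bundle and $c_1(L)$ has $s$ negative eigenvalues, then $H^i(X,L)=0$ for all $i<s$, see~\cite[th.~3.4.5]{BL}. \smallskip
\item[(H3)] The class of a non-zero effective cycle of codimension two is non-zero, and it restricts to a non-negative multiple of the volume form on every complex plane $P\subseteq V$. Indeed it is the average of the translates of a positive current.
\end{itemize}

\medskip \begin{lem} \label{lem:index}
Let $Y\subset X$ be a smooth subvariety of codimension two in an abelian variety, and let $L$ be a line bundle on $X$ whose restriction to $Y$ is ample. Then $c_1(L)$ has at most two negative eigenvalues.
\end{lem} \medskip

{\em Proof.} Otherwise $c_1(L)$ is negative definite on each member of a non-empty open set of three-dimensional subspaces $U\subseteq V$. The restriction $[Y]|_U$ depends real analytically on $U$ and is not identically zero, so we can choose $U$ in this set with $[Y]|_U\neq 0$. All bivectors of $U$ are decomposable, hence by (H3) this restriction is a non-zero positive semidefinite Hermitian form on $\Lambda^2U$. Diagonalizing $c_1(L)|_U$, we see that $c_1(L)\cdot [Y]$ restricts to a negative multiple of the volume form of $U$. So if $\omega$ is a positive semidefinite Hermitian form with radical $U$, then
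\[ \int_Y c_1(L)\cdot \omega^{g-3} \;=\; \int_X c_1(L)\cdot [Y]\cdot \omega^{g-3} \;<\; 0. \]
This is impossible since $c_1(L)|_Y$ is a K\"ahler class. \qed

\medskip

{\em Proof of theorem~\ref{thm:sub}.} Since $X$ is simple, the normal bundle $N=N_{Y/X}$ is ample~\cite[prop.~4.1]{Ha1}. By Sommese's theorem the restriction map
\[ H^k(X,\bbZ)\longrightarrow H^k(Y,\bbZ) \quad \textnormal{is bijective for} \quad k\leq 2\dim(Y)-g=g-4, \]
see~\cite{So} and also~\cite{De}. In particular this holds for $k\leq 2$. The Hodge decomposition and the exponential sequence then show that $\Pic(X)\to \Pic(Y)$ is bijective, so there is a line bundle $L$ on $X$ with $L|_Y\cong \det N$. By (H1) and lemma~\ref{lem:index} the class $c_1(L^{-1})$ has at least $g-2\geq 4$ negative eigenvalues. Hence $H^2(X,L^{-1})=0$ by~(H2).

\medskip

Under this vanishing condition the Serre construction~\cite[th.~1.1]{Ar} provides a rank two bundle $E$ on $X$ with determinant $L$ and a section whose zero scheme is $Y$. Thus $c_2(E)=[Y]$ and $E|_Y\cong N$. Write $\delta(E)=\lambda\eta^2$ as in theorem~\ref{thm:main}, and put
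\[ \eta_1 \;=\; \tfrac{1}{2}\bigl(c_1(L)+\sqrt{\lambda}\,\eta\bigr), \qquad \eta_2 \;=\; \tfrac{1}{2}\bigl(c_1(L)-\sqrt{\lambda}\,\eta\bigr). \]
Then $c(E)=(1+\eta_1)(1+\eta_2)$, and both claims follow. \qed

\medskip \begin{cor}
Let $X$ be a simple complex abelian variety of dimension $g\geq 6$. The classes of smooth subvarieties of codimension two span the same subspace of $H^4(X,\bbQ)$ as the products of two divisor classes. For $Y$ as in theorem~\ref{thm:sub}, the topological Euler characteristic is
\[ \chi(Y) \;=\; (-1)^g \sum_{i=1}^{g-1}\int_X \eta_1^i\,\eta_2^{g-i}. \]
\end{cor} \medskip

{\em Proof.} We have seen that $4[Y]=c_1(L)^2-\lambda\eta^2$. Conversely, the product of two very ample classes is the class of a smooth subvariety by Bertini's theorem. The formula for $\chi(Y)$ follows from $c(T_Y)=c(N)^{-1}$. \qed

\medskip

The bound $g\geq 6$ in theorem~\ref{thm:sub} is sharp. For a very general curve $C$ of genus five, the symmetric power $Y=C^{(3)}$ is embedded in the Jacobian, which is simple and has Picard number one. The class $c_1(N)$ is the canonical class $\theta+x$ of $Y$, where $x$ is the class of the divisor $C^{(2)}\subset C^{(3)}$, and this is not a multiple of the restricted polarization $\theta$.

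\section{From classes to bundles} \label{sec:splitting}

Let $X$ be a simple complex torus of dimension $g\geq 5$, and let $E$ be a rank two bundle on $X$. A saturated subsheaf $M\subset E$ of rank one is a line bundle. It defines a section of $E\otimes M^{-1}$ whose zero scheme $Z$ is empty or of pure codimension two, and
\begin{equation} \label{eq:sub}
\delta(E) \;=\; \mu^2-4[Z] \quad \textnormal{for} \quad \mu \;=\; 2c_1(M)-c_1(E).
\end{equation}
If $Z$ is empty, then $E/M$ is a line bundle as well. On the other hand, if $E$ is slope stable for a K\"ahler class $\omega$, then it has a Hermite--Einstein metric~\cite{UY}. It follows that
\begin{equation} \label{eq:BL}
\int_X \delta(E)\cdot \omega^{g-2} \;\leq\; 0,
\end{equation}
and in the case of equality the metric is projectively flat~\cite[th.~IV.4.7]{Ko}.

\medskip \begin{lem} \label{lem:signs}
Let $\eta$ be a non-degenerate indefinite Hermitian form on $V$. Then the function $\omega\mapsto \int_X\eta^2\cdot \omega^{g-2}$ takes positive values, negative values and the value zero on the K\"ahler cone.
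\end{lem} \medskip

{\em Proof.} Choose a basis in which $\eta$ is diagonal with entries $e_j=\pm 1$, and let $\omega$ be diagonal with entries $1/t_j>0$. The integral is a positive multiple of $\sum_{j<k}e_je_kt_jt_k$. As $g\geq 3$, both signs occur among the products $e_je_k$, and any one term can be made to dominate the sum. The last claim holds because the cone is connected. \qed

\medskip

{\em Proof of theorem~\ref{thm:nonalg}.} By Ueno's theorem~\cite[\S 10]{Ue}, a proper irreducible analytic subset of a simple torus is a point or a variety of general type, and in the second case the subtorus generated by its differences is an abelian variety. So all proper analytic subsets of $X$ are finite. If $E$ has a subsheaf of rank one, we saturate it. Then $Z$ is empty, and $E$ is an extension of line bundles.

\medskip

If there is no such subsheaf, then $E$ is stable for every K\"ahler class. Write $\delta(E)=\lambda\eta^2$ by theorem~\ref{thm:main}. If $\eta\neq 0$, then $\eta$ is non-degenerate by (H1), and it is indefinite since $X$ is not algebraic. By lemma~\ref{lem:signs} we can thus in any case find $\omega$ for which~\eqref{eq:BL} is an equality. So $\bbP(E)$ is the flat bundle attached to a homomorphism $\Lambda\to PU(2)$. Its image is abelian and has no fixed point on $\bbP^1$, since $E$ has no line subbundle. Hence the image is a Klein four-group, and some subgroup $\Lambda'\subset \Lambda$ of index two fixes two points of $\bbP^1$ that are exchanged by $\Lambda$. For the isogeny $p:V/\Lambda'\to X$ we therefore have $p^*E=L\oplus L'$ with line subbundles that are exchanged by the deck transformation. The morphism $E\to p_*L$ adjoint to the projection $p^*E\to L$ is then an isomorphism. \qed

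\medskip

On abelian varieties the scheme $Z$ need not be empty, but its positivity still forces a splitting for most signatures of $\eta$.

\medskip \begin{thm} \label{thm:semistable}
Let $X$ be a simple complex abelian variety of dimension $g\geq 5$, and let $E$ be a rank two bundle that is slope semistable for some K\"ahler class. Then $E$ is a direct sum of line bundles unless one of the following holds.
\begin{itemize}
\item[\em (a)] $\delta(E)=0$. \smallskip
\item[\em (b)] $\delta(E)=\lambda\eta^2$ with $\lambda>0$ and $\eta\in \NS(X)_\bbQ$ of signature $(g-1,1)$. \smallskip
\item[\em (c)] $\delta(E)=\lambda\eta^2$ with $\lambda<0$ and $\eta\in \NS(X)_\bbQ$ ample.
\end{itemize}
\end{thm} \medskip

{\em Proof.} Write $\delta(E)=\lambda\eta^2$, and suppose that none of the three cases holds for $\pm\eta$. Then $\eta$ is non-degenerate. If $\lambda<0$, it is indefinite; if $\lambda>0$, it is definite or has at least two eigenvalues of each sign. By lemma~\ref{lem:signs} there is in all cases a K\"ahler class $\omega$ that violates~\eqref{eq:BL}. So $E$ is not stable for $\omega$, and we find a saturated $M\subset E$ of rank one with $\int_X\mu\cdot\omega^{g-1}\geq 0$.

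\medskip

The form $\mu$ is not definite, for it would then be positive and $E$ would be unstable for all K\"ahler classes. Let $a\in V$ be any non-zero vector with $\mu(a,a)=0$. For every plane $P$ containing $a$ we get from~\eqref{eq:sub} and (H3) that
\begin{equation} \label{eq:planes}
\lambda\cdot\det(\eta|_P) \;\leq\; \det(\mu|_P) \;\leq\; 0.
\end{equation}
If $\lambda<0$, this is absurd: For a non-degenerate indefinite form, every non-zero vector lies in a plane of signature $(1,1)$. So $\lambda>0$. By our condition on the signature, every vector with $\eta(a,a)\neq 0$ then lies in a plane on which $\eta$ is definite, and~\eqref{eq:planes} shows that $\eta(a,a)=0$.

\medskip

Thus $\eta$ vanishes on the null cone of $\mu$. In particular $\mu\neq 0$, so $\mu$ is non-degenerate by (H1) and indefinite. A real quadratic form that vanishes on the null cone of a non-degenerate indefinite one is a multiple of it. Hence $\eta=s\mu$ with $s\neq 0$, and
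\[ 4[Z] \;=\; (1-\lambda s^2)\,\mu^2. \]
Since $\mu^2$ takes both signs on planes, (H3) implies that $Z$ is empty. So $E$ is an extension of the line bundle $M'=E/M$ by $M$. The class $c_1(M\otimes M'^{-1})=\mu$ is an indefinite multiple of $\eta$ and therefore has at least two negative eigenvalues. By (H2) the extension splits. \qed

\medskip

Indecomposable bundles occur in case (a), for example the non-trivial extensions of $\calO_X$ by itself. They also occur in case (b) whenever $X$ has a line bundle $L$ of signature $(g-1,1)$: Take a non-trivial extension of $\calO_X$ by $L$ and a K\"ahler class for which $L$ has degree zero. We do not know whether case (c) occurs. It would contain the pull-back of any stable rank two bundle on $\bbP^g$ under a finite morphism $X\to\bbP^g$.

\section{Translations and traces} \label{sec:trace}

We now turn to the proof of theorem~\ref{thm:main}. In this section $X$ is any complex torus and $E$ is a holomorphic vector bundle of rank two. Let $\End_0E\subset \End\,E$ be the bundle of trace-free endomorphisms. The graded algebra $H^\bullet(X,\End\,E)$ contains the exterior algebra $H^\bullet(X,\calO_X)$ via $r\mapsto r\cdot \id$. This map is injective, since its composite with the trace is multiplication by two.

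\medskip

Fix a Hermitian metric on $E$ with Chern connection $D=D'+\dbar$ and curvature form $\Theta$. We regard $a\in V$ as a constant vector field of type $(1,0)$ and write $\iota_a$ for the contraction with it. As $a$ is holomorphic, $\iota_a$ anticommutes with $\dbar$. So by the Bianchi identity the $(0,1)$-form $\Theta_a=\iota_a\Theta$ is $\dbar$-closed. We denote the class of its trace-free part by
\[ \alpha_a \;\in\; H^1(X,\End_0E). \]
It depends linearly on $a$. Up to sign it is the Kodaira--Spencer class of the family of translates of $\bbP(E)$ in the direction $a$.

\medskip \begin{lem} \label{lem:products}
For all $a\in V$ and $\xi\in H^1(X,\End_0E)$ the following identities hold in $H^2(X,\End\,E)$.
\begin{itemize}
\item[\em (a)] $\alpha_a\xi+\xi\alpha_a=0$. \smallskip
\item[\em (b)] $\alpha_a\xi-\xi\alpha_a=\tr(\alpha_a\xi)\cdot\id$.
\end{itemize}
\end{lem} \medskip

{\em Proof.} {\em (a)} Let $u$ be a $\dbar$-closed $(0,1)$-form representing $\xi$. The curvature of $\End\,E$ is the commutator with $\Theta$, so
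\[ \dbar D'u \;=\; (\dbar D'+D'\dbar)\,u \;=\; \Theta\wedge u-u\wedge\Theta. \]
Contracting with $a$ and using $\iota_au=0$, we get
\[ \Theta_a\wedge u+u\wedge\Theta_a \;=\; -\dbar(\iota_aD'u). \]
The scalar part of $\Theta_a$ anticommutes with $u$, so the left hand side represents the class $\alpha_a\xi+\xi\alpha_a$.

\medskip

{\em (b)} By the Cayley--Hamilton theorem, trace-free $2\times 2$ matrices satisfy the relation $AB+BA=\tr(AB)\cdot\id$. For forms $v=\sum_i A_i\,d\bar z_i$ and $u=\sum_j B_j\,d\bar z_j$ with trace-free coefficients this gives
\[ v\wedge u-u\wedge v \;=\; \sum_{i,j}\,(A_iB_j+B_jA_i)\,d\bar z_i\wedge d\bar z_j \;=\; \tr(v\wedge u)\cdot\id, \]
and the claim follows by passing to cohomology. \qed

\medskip \begin{prop} \label{prop:trace}
For all $a\in V$ and all $\xi,\xi'\in H^1(X,\End_0E)$ we have
\[ \tr(\alpha_a\xi)\wedge\tr(\alpha_a\xi') \;=\; 0 \quad \textnormal{\em in} \quad H^4(X,\calO_X). \]
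\end{prop} \medskip

{\em Proof.} Adding the two identities of lemma~\ref{lem:products} gives $\tr(\alpha_a\xi)\cdot\id=2\alpha_a\xi$, and part~{\em (a)} with $\xi=\alpha_a$ gives $\alpha_a^2=0$. Hence
\[ \tr(\alpha_a\xi)\wedge\tr(\alpha_a\xi')\cdot\id \;=\; 4\,\alpha_a\xi\,\alpha_a\xi' \;=\; -4\,\alpha_a^2\,\xi\xi' \;=\; 0. \]
It remains to recall that $r\mapsto r\cdot\id$ is injective. \qed

\medskip

To express this in terms of Chern classes, put $W=H^{0,1}(X)$. The class $\delta(E)$ has type $(2,2)$, so it determines and is determined by the alternating bilinear map
\[ Q:\;\; V\times V\;\longrightarrow\;\Lambda^2W, \qquad Q(a,b)\;=\;\iota_b\,\iota_a\,\delta(E). \]

\medskip \begin{cor} \label{cor:quadratic}
We have $Q(a,b)=\pi^{-2}\,\tr(\alpha_a\alpha_b)$. In particular,
\[ Q(a,b)\wedge Q(a,c) \;=\; 0 \quad \textnormal{\em for all} \quad a,b,c\in V. \]
\end{cor} \medskip

{\em Proof.} Let $\Theta^\circ$ be the trace-free part of $\Theta$. By Chern--Weil theory $\delta(E)$ is represented by $-\tr(\Theta^\circ\wedge\Theta^\circ)/2\pi^2$. If $v_1,\dots,v_g$ is a basis of $V$ with dual coordinates $z_j$, then $\Theta^\circ=\sum_j dz_j\wedge\iota_{v_j}\Theta^\circ$, and so
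\[ \delta(E) \;=\; \frac{1}{2\pi^2}\,\sum_{j,k}\,dz_j\wedge dz_k\wedge\tr(\alpha_{v_j}\alpha_{v_k}). \]
Contracting with $a$ and $b$ gives the first claim. The second one is proposition~\ref{prop:trace} for $\xi=\alpha_b$ and $\xi'=\alpha_c$. \qed

\section{Proof of the splitting theorem} \label{sec:proof}

It remains to combine the equations of corollary~\ref{cor:quadratic} with the fact that $\delta(E)$ is a rational class. We do this for an arbitrary torus. If $X$ is simple of dimension $g\geq 5$, then it has no non-zero quotient of dimension at most four, so theorem~\ref{thm:main} is a special case of the following

\medskip \begin{thm} \label{thm:general}
Let $E$ be a holomorphic vector bundle of rank two on a complex torus $X$. Then at least one of the following holds.
\begin{itemize}
\item[\em (a)] $\delta(E)=\lambda\eta^2$ with $\lambda\in\bbQ$ and $\eta\in\NS(X)_\bbQ$. \smallskip
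\item[\em (b)] $\delta(E)$ is pulled back from a quotient torus of dimension at most four. \smallskip
\item[\em (c)] $\delta(E)$ is divisible in $H^\bullet(X,\bbQ)$ by the class of a fibre of a homomorphism from $X$ onto an elliptic curve.
\end{itemize}
\end{thm} \medskip

{\em Proof.} Put $H=H^1(X,\bbC)$ and $\delta=\delta(E)\in\Lambda^4H$. Let $H_0\subseteq H$ be the smallest subspace with $\delta\in\Lambda^4H_0$, which is the image of the contraction map $\Lambda^3H^\vee\to H$ defined by $\delta$. Since $\delta$ is rational and of type $(2,2)$, the space $H_0$ is a rational Hodge substructure, hence it is the first cohomology of a quotient torus. We may assume that {\em (b)} fails, so that
\[ \dim H_0 \;=\; 2\dim (H_0\cap W) \;\geq\; 10. \]
By corollary~\ref{cor:quadratic} we can apply proposition~\ref{prop:linear} from the appendix to the map $Q$. Its third case cannot occur: If $Q$ takes values in $\Lambda^2W_0$, then $H_0\cap W\subseteq W_0$.

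\medskip

In the second case of the proposition, the space $H_1=\{\epsilon\in H\mid \epsilon\wedge\delta=0\}$ is non-zero. It is again a rational Hodge substructure, and $\delta$ is divisible by the product of the elements of a rational basis of $H_1$. So $H_1$ has dimension two or four. If the dimension were four, then $H_0=H_1$, which we have excluded. Hence $H_1$ is the first cohomology of an elliptic quotient, and {\em (c)} holds.

\medskip

In the first case we have $Q(a,b)=\varphi(a)\wedge\varphi(b)$ for a linear map $\varphi:V\to W$. The class $\zeta_0=\sum_j dz_j\wedge\varphi(v_j)$ satisfies $\iota_b\iota_a\zeta_0^2=-2\varphi(a)\wedge\varphi(b)$. So a complex multiple $\zeta\in H^{1,1}(X)$ of $\zeta_0$ has the property
\[ \delta \;=\; \zeta^2. \]
By the definition of $H_0$, the alternating form $\zeta$ has rank at least ten. We claim that $\pm\zeta$ are the only square roots of $\delta$ in $\Lambda^2H$. Indeed, if $\zeta'^2=\zeta^2$, then
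\[ (\zeta-\zeta')\wedge(\zeta+\zeta') \;=\; 0. \]
The sum of the two factors has rank at least ten, so one of them has rank at least six. By the hard Lefschetz theorem for symplectic vector spaces, multiplication with such a form is injective on $\Lambda^2H$. Hence the other factor vanishes, as claimed.

\medskip

The automorphisms of the field $\bbC$ act on $H^\bullet(X,\bbQ)\otimes\bbC$ and fix $\delta$, so by the claim they preserve the line $\bbC\zeta$. This line is therefore spanned by a rational class $\eta$, necessarily of type $(1,1)$. Then $\delta=\lambda\eta^2$, where $\lambda$ is rational because $\delta$ and $\eta^2$ are. Thus {\em (a)} holds. \qed

\medskip \begin{ex}
Case (c) is needed in every dimension $g\geq 5$. On a product of elliptic curves $X=C_1\times\cdots\times C_g$ there is a rank two bundle with
\[ c_1(E)\;=\;0 \quad \textnormal{\em and} \quad c_2(E)\;=\;f_1\cdot(f_2+\cdots+f_g), \]
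where $f_j$ is the class of a fibre of the projection to $C_j$, and it satisfies neither (a) nor~(b).
\end{ex} \medskip

Indeed, choose distinct points $p_2,\dots,p_g\in C_1$, and let $Y$ be the disjoint union of the subvarieties $\{x_1=p_j,\,x_j=0\}$ for $j\geq 2$. Let $L$ be the pull-back of a non-trivial line bundle of degree zero on $C_1$. Then $L|_Y$ and $N_{Y/X}$ are trivial and $H^2(X,L^{-1})=0$, so the Serre construction gives a bundle with the stated Chern classes. For the obvious basis of $V$ and $j,k\geq 2$, the form $Q(v_1,v_j)$ is a non-zero multiple of $d\bar z_1\wedge d\bar z_j$, while $Q(v_j,v_k)=0$. Hence $H_0=H$, and $Q$ is not of the form $\varphi(a)\wedge\varphi(b)$.

\section{Families of bundles} \label{sec:families}

So far we have used proposition~\ref{prop:trace} only for translations. For arbitrary deformations it says that the discriminant also moves like the square of a divisor class.

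\medskip

Let $S$ be a connected complex manifold with a base point $s_0$, and let $(E_s)_{s\in S}$ be a holomorphic family of rank two bundles on $X$. The difference between the discriminants of $E_s$ and $E_{s_0}$ has an Abel--Jacobi invariant
\[ \Phi(s) \;\in\; J^2(X) \;=\; H^3(X,\bbC)\,/\,\bigl(F^2H^3(X,\bbC)+H^3(X,\bbZ)\bigr). \]
It is given by the transgression form of $-\tr(\Theta^\circ\wedge\Theta^\circ)/2\pi^2$ along a path from $s_0$ to $s$, see~\cite{Gr}. The map $\Phi$ is holomorphic, and up to a universal constant its differential sends a tangent vector with trace-free Kodaira--Spencer class $\xi$ to the class of $\tr(\xi\wedge\Theta^\circ)$ in $H^{1,2}(X)$. For $\eta\in\NS(X)_\bbQ$, let $J_\eta\subseteq J^2(X)$ be the subtorus that corresponds to the Hodge substructure $\eta\cdot H^1(X,\bbQ)$.

\medskip \begin{prop}
Let $X$ be simple of dimension $g\geq 5$, and suppose that the bundles $E_s$ have discriminant $\lambda\eta^2\neq 0$ with $\eta\in\NS(X)_\bbQ$. Then $\Phi(S)\subseteq J_\eta$.
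\end{prop} \medskip

{\em Proof.} Fix $s\in S$ and $\xi\in H^1(X,\End_0E_s)$, and put $\nu(a)=\tr(\alpha_a\xi)\in\Lambda^2W$. The map $\varphi:V\to W$ given by $\varphi(a)=\iota_a\eta$ is bijective by (H1), and $Q(a,b)$ is a fixed non-zero multiple of $\varphi(a)\wedge\varphi(b)$. Proposition~\ref{prop:trace} and corollary~\ref{cor:quadratic} give
\[ \varphi(a)\wedge\varphi(b)\wedge\nu(a) \;=\; 0 \quad \textnormal{for all} \quad a,b\in V. \]
As $\dim W>3$, it follows that $\varphi(a)\wedge\nu(a)=0$ for all $a$. By the exactness of the Koszul complex there is then an element $w\in W$ with $\nu(a)=\varphi(a)\wedge w$ for all $a$. So the class of $\tr(\xi\wedge\Theta^\circ)$ is
\[ \sum_j\, dz_j\wedge\nu(v_j) \;=\; \eta\wedge w, \]
which is tangent to $J_\eta$. Hence the composite map $S\to J^2(X)/J_\eta$ is constant, and it vanishes at $s_0$. \qed

\section{Appendix: Decomposable bivectors} \label{sec:appendix}

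In this appendix $V$ and $W$ are arbitrary complex vector spaces of finite dimension. Linear maps that send non-zero decomposable multivectors to non-zero decomposable ones were studied by Westwick~\cite{We}. Since we must allow the value zero, we include a proof of the statement we need.

\medskip

Recall that $q\in\Lambda^2W$ is decomposable iff $q\wedge q=0$. If in addition $q\neq 0$, the vectors $w$ with $w\wedge q=0$ form a plane, which we call the plane of $q$. We say that a subset of $\Lambda^2W$ is {\em divisible} if it is contained in $\epsilon\wedge W$ for some non-zero $\epsilon\in W$.

\medskip \begin{lem} \label{lem:planes}
Let $S\subseteq\Lambda^2W$ be a linear subspace with $q\wedge q'=0$ for all $q,q'\in S$. Then $S$ is divisible, or $S=\Lambda^2U$ for a subspace $U\subseteq W$ of dimension three.
\end{lem} \medskip

{\em Proof.} We may assume $\dim S\geq 2$. The planes of any two non-zero elements of $S$ have a non-zero intersection. Take two distinct such planes, with intersection $\ell$ and sum $U$. Each of the other planes contains $\ell$ or lies in $U$. If all of them contain $\ell$, then $S$ is divisible. Otherwise one of them, say $P$, lies in $U$ and does not contain $\ell$. Any of our planes that contains $\ell$ meets $P$ in a second line and so lies in $U$ as well. Hence $S\subseteq\Lambda^2U$, and every proper subspace of $\Lambda^2U$ is divisible. \qed

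\medskip \begin{prop} \label{prop:linear}
Let $Q:V\times V\to\Lambda^2W$ be an alternating bilinear map such that $Q(a,b)\wedge Q(a,c)=0$ for all $a,b,c\in V$. Then at least one of the following holds.
\begin{itemize}
\item[\em (1)] $Q(a,b)=\varphi(a)\wedge\varphi(b)$ for some linear map $\varphi:V\to W$. \smallskip
\item[\em (2)] The image of $Q$ is divisible. \smallskip
\item[\em (3)] The image of $Q$ lies in $\Lambda^2W_0$ for a subspace $W_0\subseteq W$ with $\dim W_0\leq 4$.
\end{itemize}
\end{prop} \medskip

{\em Proof.} We assume that {\em (2)} and {\em (3)} fail and deduce {\em (1)}. Lemma~\ref{lem:planes} applies to each of the spaces $S_a=Q(a,V)$. In what follows, {\em general} refers to the Zariski topology.

\medskip

{\em Step 1: For general $a$ we have $\dim S_a\geq 2$.} Otherwise $\dim S_a\leq 1$ for all $a$. Fix $a$ with $S_a\neq 0$. For general $c$ the non-zero element $Q(a,c)$ spans both $S_a$ and $S_c$. So the image of $Q$ lies in the line $S_a$, and {\em (3)} holds.

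\medskip

{\em Step 2: Every $S_a$ is divisible.} Divisibility is a closed condition on $a$, because $\bbP(W)$ is complete. If it fails for some $a$, then for general $a$ we have $S_a=\Lambda^2U_a$ with $\dim U_a=3$. Since {\em (3)} fails, $U_a$ is not constant. So for general $a,b$ we have $U_a\neq U_b$ and $Q(a,b)\neq 0$. Then $P=U_a\cap U_b$ is the plane of $Q(a,b)$, and $W_0=U_a+U_b$ has dimension four. For general $c$, the planes $P_a\subset U_a$ of $Q(a,c)$ and $P_b\subset U_b$ of $Q(b,c)$ are different from $P$, hence different from each other. Both lie in $U_c$, so
\[ U_c \;=\; P_a+P_b \;\subseteq\; W_0. \]
But this gives {\em (3)}.

\medskip

By these two steps, for general $a$ the solutions $w\in W$ of the linear equations $w\wedge Q(a,-)=0$ form a line. By Cramer's rule this line is spanned by $\epsilon(a)$, where $\epsilon:V\to W$ is a homogeneous polynomial map of some degree $m$ whose coordinates have no common factor. We have
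\[ \epsilon(a)\wedge Q(a,b) \;=\; \epsilon(b)\wedge Q(a,b) \;=\; 0 \quad \textnormal{for all} \quad a,b\in V, \]
and $m>0$ since {\em (2)} fails. So for general $a,b$ the vectors $\epsilon(a)$ and $\epsilon(b)$ are independent, and
\begin{equation} \label{eq:prop}
Q(a,b) \;\in\; \bbC\cdot\epsilon(a)\wedge\epsilon(b).
\end{equation}
As {\em (3)} fails, it follows that the image of $\epsilon$ spans a space of dimension at least five.

\medskip

{\em Step 3: We have $m=1$.} Let $a,b\in V$ be general, let $T\subset V$ be their span, and let $P$ be the plane of $Q(a,b)$. The zero locus of $\epsilon$ is a cone of codimension at least two, so it meets $T$ only in the origin. For non-zero $x\in T$ we have $Q(a,b)\in S_x$ and hence $\epsilon(x)\in P$. Thus $\epsilon$ induces a morphism
\[ f:\;\;\bbP(T)\;\longrightarrow\;\bbP(P) \]
of degree $m$ between projective lines. Choose $c$ with $\epsilon(c)\notin P$ and $Q(c,a)\neq 0$, and put $\overline W=W/\bbC\epsilon(c)$. There is a linear map $\psi:T\to\overline W$ with $Q(c,x)=\epsilon(c)\wedge\psi(x)$, and $\psi\neq 0$. Since $\epsilon(x)\wedge Q(c,x)=0$, the image of $\epsilon(x)$ in $\overline W$ is proportional to $\psi(x)$ for general $x\in T$. But $P$ embeds into $\overline W$, so $f$ is given by linear forms. Hence $m=1$.

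\medskip

Now $\epsilon$ is linear of rank at least five. For general $a$, the two linear maps $b\mapsto Q(a,b)$ and $b\mapsto\epsilon(a)\wedge\epsilon(b)$ have proportional values by~\eqref{eq:prop}, and the second one has rank at least two. So the first is a scalar multiple of the second, say
\[ Q(a,b) \;=\; t(a)\cdot\epsilon(a)\wedge\epsilon(b) \quad \textnormal{for all} \quad b\in V. \]
Since $Q$ is alternating, $t(a)=t(b)$ for general $a$ and $b$. Thus $t$ is a constant, and {\em (1)} holds with $\varphi=\sqrt t\cdot\epsilon$. \qed

\end{document}
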